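\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}\newcommand{\bL}{\mathbb L}\newcommand{\bS}{\mathbb S}\newcommand{\bV}{\mathbb V}
\newcommand{\cA}{\mathcal A}\newcommand{\cJ}{\mathcal J}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\GL}{GL}
\newtheorem{thmintro}{Theorem}\renewcommand{\thethmintro}{\Alph{thmintro}}
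\newtheorem*{conj}{Shafarevich conjecture}
\newtheorem*{corintro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{defintro}{Definition}
\newtheorem*{exintro}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The Shafarevich conjecture and period maps]{The Shafarevich conjecture for varieties with a generically finite period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Shafarevich conjecture for canonically polarized varieties carrying an abelian scheme of given dimension and maximal variation, and an analogue for arbitrary period maps of geometric origin. There are no conditions on Hodge numbers, normal bundles or monodromy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

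Fix a number field $K\subset\C$ and a finite set $\Sigma$ of its primes. A smooth projective geometrically connected variety is \emph{canonically polarized} if its canonical bundle is ample, and Hilbert polynomials refer to this bundle. Such a variety over $K$ has \emph{good reduction} if it extends to a smooth projective $\cO_{K,\Sigma}$-scheme with relatively ample canonical bundle. Our subject is the following case of the Lang--Vojta conjecture:

\begin{conj}
The canonically polarized varieties over $K$ with good reduction and a given Hilbert polynomial form finitely many isomorphism classes.
\end{conj}

Faltings proved this for curves \cite{Fa}, and finiteness for several explicit classes of varieties has been reduced to his theorem on abelian varieties; see e.g.\ \cite{An96,JL}. The method of Lawrence and Venkatesh \cite{LV} needs no such reduction, but it only shows that integral points are not dense. To get finiteness one has to apply it to every subvariety of the moduli space. Lawrence and Sawin achieved this for hypersurfaces in abelian varieties \cite{LS}. Kr\"amer and Maculan, using \cite{JKLM}, did so for varieties whose Albanese morphism is unramified with ample normal bundle, under numerical conditions \cite{KM1,KM2}. These proofs twist cohomology by characters of the fundamental group, so they need many $1$-forms. For general period maps one has nondensity results \cite{LV,BKU2} and upper bounds for the number of points of bounded height \cite{ELV}.

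In this paper the abelian variety is replaced by a period domain, and the characters by representations of a semisimple group:

\begin{defintro}
A polarizable integral variation of Hodge structure on a smooth projective complex variety has \emph{maximal variation} if its period map is generically finite onto its image. A smooth projective family has maximal variation if its cohomology does.
\end{defintro}

\begin{exintro}
Let $W$ be a connected Shimura variety of abelian type and neat level. A finite \'etale cover of $W$ has a finite morphism to a Siegel modular variety, so by Weil restriction $W$ carries an abelian scheme with finite period map. Its pull-back has maximal variation on every smooth projective variety mapping generically finitely into $W$. If $W$ is compact, this includes all ramified covers of $W$. It also includes the smooth complete intersections $Y\subset W\times B$ of ample divisors with $2\le\dim Y\le\dim W$, for any smooth projective $B$. If $B$ is simply connected and $\pi_1(W)$ has property (T), then no finite \'etale cover of $Y$ has a nonzero $1$-form.
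\end{exintro}

\subsection{Intrinsic results}
Our main result is the following:

\begin{thmintro}\label{A}
Fix $P\in\Q[t]$ and $g\ge1$. The canonically polarized varieties $Y$ over $K$ with good reduction and Hilbert polynomial $P$ such that $Y_\C$ carries an abelian scheme of relative dimension $g$ and maximal variation form finitely many $K$-isomorphism classes.
\end{thmintro}

The abelian scheme need not be defined over $K$. Its period map may be ramified, contract subvarieties, and have a singular image of any codimension. Smooth projective subvarieties of Shimura varieties of neat level are canonically polarized, so we obtain:

\begin{corintro}
Fix $P\in\Q[t]$ and a Shimura variety $W$ of abelian type and neat level. Up to $K$-isomorphism, only finitely many smooth projective varieties over $K$ with good reduction and Hilbert polynomial $P$ embed in $W$ over $\C$.
\end{corintro}

\subsection{Extrinsic results}
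The proof does not use the finiteness theorem for abelian varieties, and it applies to Hodge structures of any weight:

\begin{thmintro}\label{B}
Fix $P\in\Q[t]$ and a projective variety $W$ over $K$ carrying a smooth projective family with finite period map. Up to $K$-isomorphism, only finitely many canonically polarized varieties over $K$ with good reduction and Hilbert polynomial $P$ admit a $K$-morphism to $W$ that is generically finite onto its image.
\end{thmintro}

Both theorems follow from a statement about families:

\begin{thmintro}\label{C}
Let $\cX\to\cY\to S$ be smooth projective morphisms of varieties over $K$. Suppose that for all $s\in S(\C)$ the variety $\cY_s$ is canonically polarized and $\cX_s\to\cY_s$ has maximal variation. Then the fibers of $\cY$ over the $\cO_{K,\Sigma}$-points of any model of $S$ form finitely many $\bar K$-isomorphism classes.
\end{thmintro}

These results are not effective. They complement those of \cite{LS,KM1,KM2} and do not contain them, since our varieties have nonabelian fundamental group.

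\subsection{Growth of the level}
We will not determine any monodromy group. Instead we use the following invariant, studied by Baldi, Klingler and Ullmo \cite{BKU}. Each complex simple factor $\fm_i$ of the algebraic monodromy Lie algebra of a variation of Hodge structure has a Hodge decomposition. Its \emph{level} is the largest $p$ with $\fm_i^{p,-p}\ne0$.

Let $\pi\colon\cY\to S$ be a family of canonically polarized varieties of dimension $d$ over a smooth connected complex variety. Let $\bV$ be a polarizable integral variation on $\cY$ with maximal variation on the fibers. In section~\ref{setup} we derive from it a variation $\bL$ by a tensor construction, and we put
\[\bH_k\;:=\;R^d\pi_*\Sym^k\bL.\]

\begin{thmintro}\label{D}
Let $\ell_k$ be the largest level of a simple factor of the monodromy of $\bH_k$. If $\pi$ is not isotrivial, then $\ell_k/\log k$ is unbounded.
\end{thmintro}

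For the proof we treat $1/k$ as Planck's constant. In section~\ref{local} we show that on classes concentrated near a point, the Hodge grading of $\bH_k$ is given by an element of a Weyl algebra. If the level grows slowly, its Hamiltonian flow traces out algebraic curves in the period image of $\cY_s$. In section~\ref{image} we deduce that this image does not depend on $s$, and in section~\ref{branch} that the branch locus does not either. The analysis uses peak sections as in \cite{Ti}. It is inspired by the curvature formula of \cite{Be} and by the semiclassical study of symmetric powers of flat bundles in \cite{BMZ}.

\subsection{Nondensity of integral points}
The arithmetic input is a form of the Lawrence--Venkatesh method for arbitrary monodromy groups:

\begin{thmintro}\label{E}
There is an absolute constant $C_0$ with the following property. Let $S$ be a smooth geometrically connected variety over $K$ and $\cZ\to S$ a smooth projective morphism. Suppose that the monodromy of its cohomology has more than $2\dim S$ simple factors $\fm_i$ of level $>C_0\log\dim\fm_i$. Then the $\cO_{K,\Sigma}$-points of any model of $S$ are not Zariski dense.
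\end{thmintro}

The difficulty here is that the Galois representations are not known to be semisimple. This is handled in \cite{LV,LS,KM1} by inequalities between Hodge numbers. We compare instead two $p$-adic places that correspond to complex conjugate embeddings, using semi-invariants.

\subsection*{Conventions}
Models are separated and of finite type. We freely enlarge $\Sigma$. After doing so, integral points lift along a proper birational morphism wherever it is an isomorphism. After also enlarging $K$, they lift along finite \'etale covers by Chevalley--Weil.

We index Hodge decompositions by the \emph{depth}, which is $-p$ up to a shift. Thus the Hodge filtration $F_\bullet$ increases and the Higgs field $\theta$ raises the depth by one. The \emph{grading operator} acts by $j$ in depth $j$.

\section{Proof of theorems \ref{A}, \ref{B} and \ref{C}}

\subsection{Proof of theorem \ref{C}}
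Passing to resolutions of the components of the closure of the integral points, we may assume that $S$ is smooth and geometrically connected, with dense integral points. Suppose that $\cY\to S$ is not isotrivial, and let $\bV$ be the cohomology of $\cX\to\cY$. The rank of $\bH_k$ is bounded by a polynomial in $k$. So by theorem~\ref{D}, the monodromy algebras of the $\bH_k$ have factors $\fm_i$ of level $>C_0\log\dim\fm_i$, with infinitely many different levels.

Each $\bH_k$ is, up to Tate twist, a direct summand of the cohomology of a fiber power $\cX\times_\cY\cdots\times_\cY\cX\to S$. A finite disjoint union of such powers therefore contradicts theorem~\ref{E}.\qed

\subsection{Models}
We include the next lemma in order not to rely on boundedness results in positive characteristic.

\begin{lemma}
Given $P$, after enlarging $\Sigma$ there is an $m$ such that $\omega^{\otimes m}$ is very ample on the good model of every $Y$ over $K$ with good reduction and Hilbert polynomial $P$.
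\end{lemma}

\begin{proof}
We follow \cite{Ka}. By \cite{Ma}, \cite{AK} and Noetherian induction, there are finitely many weakly semistable morphisms $f\colon X\to B$ of projective varieties such that each $Y_{\bar K}$ is birational to a fiber over the open stratum of some $B$. The relative canonical model $X^c\to B$ exists \cite{BCHM}. It is flat with reduced fibers, which over the open stratum are the canonical models of those of $f$ \cite{Ka}. Choose $m$ such that $f_*\omega_{X/B}^{\otimes m}$ generates the $m$-canonical ring of $X^c/B$, compatibly with base change. Spread everything out, keeping $f$ log smooth.

Let $\cY$ be the good model of $Y$ over a discrete valuation ring $R$ in a sufficiently large number field. The corresponding point of $B$ extends to $R$. The rational map $\cY\dashrightarrow X_R$ is defined in codimension one, and relative logarithmic forms pull back to regular forms since $\cY/R$ is smooth. So the $m$-canonical ring of $X^c_R$ is contained in that of $\cY$. Conversely, $X^c_R$ is normal and is smooth over $R$ in codimension one, so pluricanonical forms on $\cY$ are regular on it. The two rings thus agree.
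\end{proof}

We may assume that $\cO_{K,\Sigma}$ is principal. Then our varieties give integral points of a model of the Hilbert scheme $H$ of smooth $m$-canonically embedded varieties with Hilbert polynomial $P$.

It suffices to count them up to $\bar K$-isomorphism. Indeed, by \cite{MM} the isomorphisms between the good models of $Y$ and of a twist of $Y$ form a torsor under the automorphism scheme of the former. This group scheme is finite \'etale after enlarging $\Sigma$, so it has finitely many torsors by Hermite--Minkowski.

\subsection{Proof of theorem \ref{B}}\label{bounded}
The Griffiths line bundle $\bigotimes_j\det F_j$ is ample on $W$. By the Schwarz lemma~\ref{schwarz}, its degree on a curve mapping to $W$ is bounded in terms of the genus. Apply this to linear curve sections of $Y$. By the Khovanskii--Teissier inequalities, the graphs of all morphisms $Y\to W$ then have bounded degree.

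So the scheme of generically finite morphisms from fibers of the universal family into $W$ is of finite type over $H$. It is proper over $H$, because $W$ contains no rational curves and generic finiteness is the positivity of an intersection number. Its $K$-points above integral points are therefore integral, and theorem~\ref{C} applies.\qed

\subsection{Proof of theorem \ref{A}}
Let $S$ be a resolution of a component of the closure of the relevant points in $H$, and let $\cY\to S$ be the induced family. By Noetherian induction it is enough to treat the points in a dense open subset of $S$. We first work over $\C$. Let $\cA$ be the Siegel modular variety of genus $8g$ and level $3$.

By Zarhin's trick, each of our varieties has an \'etale cover of bounded degree that maps generically finitely into $\cA$. These maps are bounded as in section~\ref{bounded}. Since they exist for a dense set of fibers, we find an \'etale morphism $S'\to S$ from a connected variety, a finite \'etale cover $\cY'\to\cY_{S'}$ with connected fibers over $S'$, and a morphism $\cY'\to\cA$ that is generically finite on these fibers.

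Let $G\subset\mathrm{Sp}_{16g,\Q}$ be the connected monodromy group of a fiber $Y'$, with Lie algebra $\fg$ and bounded symmetric domain $D$. The group $\pi_1(\cY')$ acts on $\fg$ through its action on $\pi_1(Y')\subset\pi_1(Y)$. This action factors through its image in $\pi_1(\cY)$, which has finite index. Hence $\fg$ defines a local system on a finite Galois \'etale cover $\cY_1\to\cY$. We may assume that its monodromy lies in the level $3$ subgroup $\Gamma\subset G(\mathbb R)^+$.

A Hodge decomposition on an irreducible local system is unique up to shift \cite{De87}, and on the simple factors of $\fg$ the bracket fixes the shift. So the Hodge structure descends to a dense open subset of $\cY_1$. As $D$ is bounded, its period map extends to a morphism $\cY_1\to\Gamma\backslash D\to\cA$.

Let $\cY_1\to S_1\to S$ be the Stein factorization, so that $S_1\to S$ is finite \'etale. The morphism $\cY_1\to\cA$ is generically finite on the fibers over $S_1$, and we can specialize it to one defined over a number field with the same property. Theorem~\ref{C} applies to $\cY_1\to S_1$. Our varieties are thus quotients of finitely many canonically polarized varieties, each of which has finitely many automorphisms.\qed

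\section{Proof of theorem \ref{E}}

\subsection{Hodge theory}\label{hodge}
Consider a polarizable integral variation on a smooth connected complex variety $S$. Its monodromy algebra $\fm=\bigoplus\fm_i$ is semisimple and is an ideal in the generic Mumford--Tate algebra \cite{De71,An92}. Locally the grading operator is $\mu'+\sum\mu_i$, where $\mu_i\in\fm_i$ and $\mu'$ is flat and commutes with $\fm$. The period map sends the universal cover of $S$ onto a Zariski dense subset of a product of flag varieties $\check D=\prod\check D_i$. We use two facts:
\begin{enumerate}
\item[(H1)] Every simple root of $\fm_i$ has depth $0$ or $1$. The depth one part of $\fm_i$ is a sum of distinct irreducible modules under the Levi subgroup, one for each simple root of depth $1$, and no component of $\theta$ in these modules vanishes identically.
\item[(H2)] Let $V\subset\check D$ be an irreducible subvariety and $U$ a component of its preimage in the universal cover. If $U$ has Zariski dense image in $S$, then $\dim U\le\dim S-\codim V$.
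\end{enumerate}
For (H1), project to the Grassmannian attached to a simple root of positive depth. The projected period map is not constant, and Griffiths transversality gives the claim; compare \cite{BKU}. Fact (H2) is the Ax--Schanuel theorem \cite[th.~1.1]{BT}.

\subsection{Dense orbits}
For a cocharacter $\beta$ of a group $G$, write $P_\beta$ for the associated parabolic subgroup and $U_\beta$ for its unipotent radical.

\begin{proposition}\label{orbits}
Let $G$ be a simple adjoint complex group and $H\subset G$ a connected reductive subgroup with maximal torus $T$. Let $Z$ be the centralizer of $T$ in $G$, let $\beta$ be a cocharacter of $G$ commuting with $H$, and put $U=U_\beta$. Let $\mu_0,\mu_1$ be cocharacters of $T$ such that
\begin{enumerate}
\item each $\mu_i$ takes only the values $0,1$ on some basis of the roots of $G$;
\item $\mu_0+\mu_1$ is orthogonal to all characters of $H$;
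\item for $i=0,1$ there is a point $F_i\in HP_{\mu_i}/P_{\mu_i}$ with $ZUF_i$ dense in $G/P_{\mu_i}$.
\end{enumerate}
Then the level of $\mu_0$ is at most $C_0\log\dim G$, for an absolute constant $C_0$.
\end{proposition}

\begin{proof}
By (1) the level is bounded for exceptional groups. So, allowing rational cocharacters, we may take $G=\mathrm{SL}(V)$, $\mathrm{SO}(V)$ or $\mathrm{Sp}(V)$. By (1) the weights of $\mu_i$ on $V$ form a progression with difference one. Condition (3) is open, so we may take $F_i$ general in its $H$-orbit. Note that $\beta$ takes values in $Z$, and that
\begin{equation}\label{limit}
\lim_{t\to0}\beta(t)uF_i=F_i\qquad\text{for }u\in U.
\end{equation}

\emph{Step 1.} Let $\mu=\mu_i$, let $\chi$ be a weight of $T$ on $V$, and let $w$ lie in the Weyl group of $H$. We claim that $a=\langle\chi,\mu\rangle$ and $b=\langle w\chi,\mu\rangle$ differ by less than $8$.

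Suppose $a-b\ge8$. In the self-dual cases we may assume $a\ge|b|$, replacing $(\chi,w\chi)$ by $(-w\chi,-\chi)$ if needed. For $j\in\{a-1,a\}$ let $V^j$ be the sum of the $T$-weight spaces on which $\mu\ge j$. Let $V'^j$ be obtained from it by replacing $V_\chi$ with $V_{w\chi}$. For a flag $F^\bullet\in G/P_\mu$ put
\[r_j(F)=\det(F^j\to V'^j)\,/\,\det(F^j\to V^j),\]
using the projections along the other weight spaces.

The numerator is not identically zero. In the self-dual cases, write $V'^j$ in a hyperbolic basis as the sum of an isotropic and a nondegenerate coordinate subspace. As $\dim V'^j\le\frac12\dim V-2$, we can replace the latter by the graph of an anti-isometry to unused coordinates, which gives an isotropic $F^j$ projecting onto $V'^j$.

Both $r_j$ are semi-invariants of $Z$ with the same nontrivial character. Their ratio is not constant: otherwise the nonconstant function $r_a$ would be right invariant under two distinct maximal parabolic subgroups. Their character is trivial on $\beta$, because $\beta$ commutes with $H$. Since they are regular at the general point $F_i$, they are constant on $UF_i$ by \eqref{limit}. So $r_a$ and $r_{a-1}$ satisfy a linear relation on $ZUF_i$, contradicting (3).

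Averaging over the Weyl group of $H$ and using (2), we obtain
\begin{equation}\label{sixteen}
|\langle\chi,\mu_0+\mu_1\rangle|<16\qquad\text{for all weights $\chi$ of $V$.}
\end{equation}

\emph{Step 2.} Suppose that the level of $\mu_0$ exceeds a large multiple of $\log\dim V$. By the pigeonhole principle there are an integer $n$ and weights $\chi_1,\dots,\chi_{10}$ with $n\le\dim V_{\chi_j}<2n$ whose values on $\mu_0$ increase in steps of at least $32$. In the self-dual cases we take these values positive. By \eqref{sixteen} their values on $\mu_1$ decrease.

Let $\fn_i\subset\operatorname{Lie}G$ be the part of negative $\mu_i$-weight. The $Z$-module
\[\fa=\bigoplus_{j<j'}\Hom(V_{\chi_{j'}},V_{\chi_j})\]
is a summand of $\fn_0$, and its dual is a summand of $\fn_1$. We have $\dim\fa\ge45n^2$, while $Z$ acts on $\fa$ through a group of dimension $<40n^2$. So there is a nonconstant rational invariant. It is a quotient of two independent polynomial semi-invariants $f,f'$ with the same character $\vartheta$. As $Z$ is reductive, there is also a nonzero semi-invariant $f^\vee$ on $\fa^\vee$ with character $-\vartheta$.

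View these as functions on the big cells $\fn_i\subset G/P_{\mu_i}$. These cells contain $F_i$, hence $ZUF_i$ by \eqref{limit}. By (3), $f$ is not zero on $UF_0$, so \eqref{limit} gives $\langle\vartheta,\beta\rangle\ge0$. The same argument for $f^\vee$ gives $\langle\vartheta,\beta\rangle\le0$. Thus $f$ and $f'$ are constant on $UF_0$ and satisfy a linear relation on $ZUF_0$, a contradiction.
\end{proof}

\subsection{Choice of the prime}
Suppose that in theorem~\ref{E} the set $\Xi$ of integral points is dense. We will repeatedly replace $\Xi$ by a dense subset. After a finite \'etale cover, the algebraic monodromy group is connected. It is the pointwise stabilizer of its invariants in finitely many tensor powers. By \cite{De71} these invariants are the images of the cohomology of smooth compactifications of fiber powers of $\cZ$. So $\fm$ has Betti, de Rham and \'etale realizations that correspond under all comparison isomorphisms.

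By Faltings' finiteness lemma \cite[lemma~2.3]{LV}, we may assume that the Frobenius polynomials of $H^*(\cZ_s)$ at almost all places do not depend on $s\in\Xi$. We use three theorems of Serre \cite{Se}; see also \cite[th.~2.6]{Hui}:
\begin{itemize}
\item the rank of the $p$-adic algebraic monodromy group $\mathcal G_s$ of $H^*(\cZ_s)$ does not depend on $p$;
\item after a finite extension of $K$, this group is connected for all $p$;
\item then the Frobenius eigenvalues generate a group of rank $\rk\mathcal G_s$ at a set of places of density one.
\end{itemize}
All this depends only on the Frobenius polynomials. Choose a large prime $p$ that splits completely in $K$ and such that all places above $p$ belong to this set.

Identify $\bar\Q_p$ with $\C$. The inclusion $K\subset\C$ and its complex conjugate give embeddings $\tau_0,\tau_1\colon K\to\Q_p$. We may assume that $\Xi$ lies in one residue disk for each of them. On this disk the Gauss--Manin connection identifies de Rham cohomology with a fixed crystalline cohomology group, with its subalgebra $\fm$ and its linear Frobenius $\varphi_i$. We get a $p$-adic period map $\Phi_i$ to the product of the flag varieties of the simple factors \cite[sect.~3]{LV}.

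\subsection{Conclusion of the proof}
Fix $s\in\Xi$ and a simple factor of the \'etale realization of $\fm$ over $\bar\Q_p$, with adjoint group $G$. As $\mathcal G_s$ is connected, the Galois group acts on this factor through a representation $\rho$ with values in $G$. Write the Zariski closure of its image as $H\ltimes U'$, with $H$ reductive and $U'$ unipotent. By \cite{BoT} there is a cocharacter $\beta$ commuting with $H$ such that $U'\subset U:=U_\beta$. Let $\rho^{ss}$ be the projection of $\rho$ to $H$.

Crystalline comparison at $\tau_i$ is a fiber functor on the representations of $\mathcal G_s$. Identify it with the forgetful functor. Then $\varphi_i\in\mathcal G_s$, and the Hodge filtration is split by a cocharacter of $\mathcal G_s$. By \cite{KaM} and the choice of $p$, the semisimple part $\varphi_i^{ss}$ generates a dense subgroup of a maximal torus. We can thus arrange that its image in $G$ generates a dense subgroup of a given maximal torus $T\subset H$. The corresponding component of $\Phi_i(s)$ then lies in
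\[W_i=ZUF_i,\qquad F_i\in HP_{\mu_i}/P_{\mu_i}.\]
Here $Z$ is the centralizer of $T$, the cocharacter $\mu_i$ takes values in $T$, and $F_i$ is the Hodge filtration of $\rho^{ss}$.

Condition (1) of proposition~\ref{orbits} holds by (H1). For a character $\chi$ of $H$, the Galois character $\chi\circ\rho^{ss}$ is Hodge--Tate and pure of weight zero. It therefore comes from an algebraic Hecke character of weight zero, whose exponents at conjugate embeddings are opposite. This is condition (2). Hence if the factor has level $>C_0\log\dim G$ at $\tau_0$, then $W_0$ or $W_1$ is not dense.

As $s$ varies, only finitely many subsets $W_i$ of the fixed crystalline flag varieties occur. Indeed, $Z$ is the centralizer of $\varphi_i^{ss}$, so it is independent of $s$. By Faltings' lemma and \cite{Ri}, the representations $\rho^{ss}$ form finitely many $G$-conjugacy classes. So the points $F_i$ lie in finitely many $Z$-orbits. Up to conjugation by $Z$ there are finitely many pairs $(U,A)$, where $A$ is the connected center of the centralizer of $\beta$. Finally, $A$ fixes $F_i$, and the $A$-fixed locus in a $Z$-orbit is a finite union of orbits of the centralizer $Z^A$, which normalizes $U$.

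There are more than $2\dim S$ factors of large level. So for one index $i$ and a dense subset of $\Xi$, the points $\Phi_i(s)$ lie in a fixed subvariety $V$ of codimension $>\dim S$.

We finish as in \cite[sect.~9]{LV}. The analytic subset $\Phi_i^{-1}(V)$ of the closed polydisk of radius $|p|$ has finitely many irreducible components. Take one containing a dense subset of $\Xi$, and a point $s$ of that subset. The $p$-adic and complex period maps at $s$ are given by the same power series. By (H2), a nonzero algebraic function vanishes on the complex germ of the preimage of $V$. It then vanishes on the formal germ, hence on our component. This contradiction proves theorem~\ref{E}.\qed

\section{Variations of small level}

The remaining sections prove theorem~\ref{D}. From now on we work over $\C$.

\subsection{Setup}\label{setup}
Let $\fg\subset\End\bV_\Q$ be the Lie algebra of the algebraic monodromy along the fibers of $\pi$. By the theorem of the fixed part it is a subvariation on $\cY$. It still has maximal variation on the fibers, since it is semisimple and contains the Higgs field in the fiber directions. Let $G$ be its adjoint group and $\check D$ its flag variety. From now on, the period map means that of $\fg$. Put
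\[\bL=\bigotimes_j{\textstyle\bigwedge^{\rk F_j\fg}}\,\fg,\qquad\bS_k=\Sym^k\bL,\qquad N=\rk\bL-1.\]

We let the depths of $\bL$ run from $0$ to $r$. Then $L=F_0\bL$ is a line bundle that embeds $\check D$ in $\mathbb P(\bL)$. Its curvature is semipositive, with the same kernel as the derivative of the period map. In particular $L$ is big on the fibers. The flat Hermitian form $h$ has sign $(-1)^j$ in depth $j$. We extend it to $\bS_k$ by $h(v^k,w^k)=h(v,w)^k$.

A $(p,q)$-form on a fiber with values in the depth $j$ part of $\bS_k$ is given depth $j+d-p$. Harmonic forms then yield the Hodge decomposition and the Hodge metric of $\bH_k$ \cite[sect.~2]{Zu}. The decomposition is orthogonal for the pairing $h$ given by integration. We have $F_0\bH_k=\pi_*(\omega_{\cY/S}\otimes L^k)$ and $\rk\bH_k=O(k^N)$. Let $\mu_k$ be the grading operator of $\bH_k$. We assume
\begin{equation}\label{small}
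\ell_k=O(\log k)
\end{equation}
and will show that $\pi$ is isotrivial.

\subsection{Two estimates}
We need the Ahlfors--Schwarz lemma in a form that does not involve the rank.

\begin{lemma}\label{schwarz}
For a polarized complex variation on the unit disk with depths in $[0,\ell]$ and grading operator $\mu$, the operator norms on $|s|\le\frac12$ satisfy
\[\|\theta\|\ll\ell,\qquad\|\partial_s^a\partial_{\bar s}^b\mu\|\ll_{a,b}\ell^{a+b+1}.\]
\end{lemma}

\begin{proof}
Let $\lambda_j$ be the squared norm of $\theta\colon\mathrm{gr}_{j-1}\to\mathrm{gr}_j$. The curvature of $\mathrm{gr}_j$ is $\theta^*\theta-\theta\theta^*$. Testing on holomorphic extensions of a vector and a covector that realize the norm at a point gives
\[\partial_s\partial_{\bar s}\log\lambda_j\ge2\lambda_j-\lambda_{j-1}-\lambda_{j+1}\]
in the barrier sense. Put $c_j=j(\ell+1-j)$, so that $2c_j-c_{j-1}-c_{j+1}=2$. After shrinking the disk slightly, $(1-|s|^2)^2\lambda_j/c_j$ attains its maximum over $j$ and $s$. The inequality shows that this maximum is at most $1$.

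So on a disk of radius $\epsilon/\ell$, flat transport is close to a unitary transport preserving the grading. For $s,s'$ in such a disk, the projector onto $F_j(s)$ along $F_j(s')^\perp$ is therefore bounded. It is holomorphic in $(s,\bar s')$, and Cauchy's estimates conclude the proof.
\end{proof}

Call a simple factor of the monodromy of $\bH_k$ \emph{small} if its rank is at most $8N+8$, and \emph{large} otherwise. By (H1), the levels of small factors are bounded by an integer $\ell$ independent of $k$.

\begin{lemma}\label{large}
Let $X_k$ lie in the sum of the large factors, with $\|\ad X_k\|$ bounded by a power of $\log k$. Then the norm of $X_k$ on $\bH_k$ is $O(k^{1/4})$.
\end{lemma}

\begin{proof}
We may assume that $X_k$ is Hermitian. Consider an irreducible constituent, of highest weight $\sum a_i\varpi_i$ and dimension $O(k^N)$. By Weyl's formula only $O(\log k)$ of the $a_i$ are nonzero. In a factor of rank $n$, each simple coroot occurs in positive coroots of all heights $1,\dots,n$. So the dimension is at least $\binom{a_i+n}{n}$, and $a_i=O(k^{1/8})$ for the large factors.

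These factors are classical. In a fundamental representation of dimension $m$ the norm of $X_k$ is thus $O(\log m)\|\ad X_k\|$, as one sees on exterior powers and spin representations. Since $m=O(k^N)$ when $a_i\ne0$, the claim follows.
\end{proof}

\section{A local model for the Hodge grading}\label{local}

\subsection{The Weyl algebra}
Fix a very general point $y_0\in\cY$. Restrict the family to a small disk centered at $\pi(y_0)$, in any direction, with coordinate $s$. Write $Y_s$ for the fibers.

Choose a flat basis $e_0,\dots,e_N$ of $\bL$ near $y_0$, orthogonal with $h(e_i,e_i)=\epsilon_i=\pm1$, such that $e_i$ has pure depth $w_i$ at $y_0$. We require that $e_0$ spans $L$ and that $e_1,\dots,e_d$ span $\theta(TY_0)e_0$ there. Put $e(x)=e_0+\sum x_ie_i$ for $x\in\C^N$. The period map embeds a neighborhood in $Y_s$ into $\C^N$ as a graph $x=x(y,s)$ over the first $d$ coordinates $y$.

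For $j>d$ extend $e_j$ to a holomorphic section $f_j(y,s)$ of $F_{w_j}\bL$ lying in the span of $e_{d+1},\dots,e_N$. The equation
\[e(x)=e(x(y,s))+\sum_{j>d}t_jf_j(y,s)\]
defines coordinates $(y,t)$ on $\C^N$ depending on $s$, in which $Y_s=\{t=0\}$. A differential operator $P$ on $\C^N$ gives a local holomorphic form of top degree on $Y_s$ with values in $\bS_k$:
\[\alpha(P)=(Pe^k)|_{t=0}\;dy_1\cdots dy_d.\]

Put $\hbar=1/k$ and $\xi_i=\hbar\partial_{x_i}$. Give $x_i,\xi_i$ degree one and $\hbar,s,\bar s$ degree two. Let $\cW$ be the completed Weyl algebra in these variables. Then $\hbar^{-1}\cW$ is a Lie algebra. Let $\cM$ be the completion, for the degree, of the right module
\[\cW[\hbar^{-1}]\,\Big/\sum t_j\cW[\hbar^{-1}]+\sum\partial_{y_i}\cW[\hbar^{-1}].\]
The relations correspond to zero or exact forms $\alpha(P)$. This is a Fock module, hence faithful, with topological basis $y^a(\hbar\partial_t)^b$. The Euler operator $E=\sum w_jt_j\partial_{t_j}$ acts on such a monomial by $w\cdot b$. Let $F_j\cM$ be the closed span of those with $w\cdot b\le j$. Their forms have values in $F_j\bS_k$.

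We work on $|s|\le1/k$, where $|e|^k\ll e^{-k|y|^2/4}$ on $Y_s$. For $i>0$ the component of $e_i$ along $L$ is $O(|y|+|s|)$. Replacing a factor of $e^k$ by an orthogonal unit vector multiplies the norm by about $k^{-1/2}$. So an operator $P$ of degree $\ge n$ satisfies
\begin{equation}\label{gauss}
|\alpha(P)|\ll k^{-n/2}(1+k|y|^2)^{C}|e|^k
\end{equation}
with constants depending on $P$. We may thus read formal series as asymptotic expansions.

Call a sequence of sections \emph{moderate} if each derivative is bounded by some power of $k$, and \emph{negligible} if each derivative is bounded by every power of $k$. Let $\kappa$ be a cutoff function equal to $1$ near $y=0$.

\begin{lemma}\label{peak}
There is a linear map $\iota$ from $\cM$ to moderate sections of $\bH_k$ modulo negligible ones with the following properties:
\begin{enumerate}
\item $\iota[P]$ is represented by a closed form that differs negligibly from $\kappa\alpha(P)$, and $\iota$ preserves $F_\bullet$.
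\item $\iota$ intertwines the Gauss--Manin connection with a connection on $\cM$ that satisfies the Leibniz rule for the derivations $\partial_s,\partial_{\bar s}$ of $\cW$.
\item The pairing $h(\iota m,\iota m')$ is nondegenerate modulo negligible terms. If $m|_{s=0}$ has degree exactly $n$, then $\|\iota m\|\asymp k^{-(d+n)/2}$ at $s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $F_j\bS_k=L^{k-j}\otimes F_j\bS_j$. As $L$ is relatively big and $y_0$ is very general, $F_j\bS_j\otimes L^n$ is generated near $y_0$ by sections over the whole family, for some $n$. So to globalize the form of a basis monomial it suffices to globalize local sections of $\omega_\cY\otimes L^{k-j-n}$.

Cut these off and solve the $\bar\partial$-equation with the Hodge metric and the extra weight $e^{-k^2|s|^2}$. The curvature is semipositive, and positive on the support of the exponentially small error term. By \cite{Dem} the correction is exponentially small. This defines $\iota$ on the basis, and \eqref{gauss} gives (1).

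For (2), compute the Gauss--Manin derivative with a lift of $\partial_s$ that is the coordinate field near $y_0$. It differentiates $\alpha(P)$, and the terms containing derivatives of $\kappa$ are negligible.

For (3), rescale $y$ by $k^{1/2}$. After dividing each basis monomial of degree $n$ by $k^{-(d+n)/2}$, their Gram matrix tends entrywise to a diagonal matrix of nonzero Gaussian integrals.
\end{proof}

Every $X\in\cW$ has an adjoint $X^*\in\cW$, even for the pointwise pairing of the forms $\alpha(P)$. Indeed, the elementary endomorphisms $e_0\mapsto e_i$ and $e_i\mapsto e_0$ of $\bL$ act on $e^k$ as $\hbar^{-1}\xi_i$ and $\hbar^{-1}x_i(1-x\cdot\xi)$. Hence
\begin{equation}\label{adjoint}
\xi_i^*=\epsilon_ix_i(1-x\cdot\xi),
\end{equation}
and the $\xi_i,\xi_i^*$ generate $\cW$ topologically over the scalars.

\subsection{Main result}
\begin{proposition}\label{grading}
There is an $n\in\hbar^{-1}\cW$ of positive degree, with only positive weights for $\ad E$, such that $\mu=e^nEe^{-n}\in\hbar^{-1}\cW$ satisfies
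\[\iota(m\mu)=\mu_k\,\iota(m)\qquad\text{for all }m\in\cM.\]
Moreover, if $[P]\mu=j[P]$, then $\kappa\alpha(P)$ pairs negligibly with every moderate closed local $d$-form of depth $<j$.
\end{proposition}

\begin{proof}
Both $E$ and $E^*$ are equal to $\sum_{j>d}w_jx_j\partial_{x_j}$ up to terms of positive degree. As $\ad E$ is invertible in positive weights, we can find $n$ degree by degree such that $E'=e^{-n}E^*e^n$ has only weights $\le0$.

An element of weight $a$ lowers the $E$-eigenvalues in $\cM$ by $a$. So the $j$-eigenspace of $\mu$ lies in $F_j\cM$. Also, $E'$ preserves the closed span of the $E$-eigenspaces with eigenvalue $\ge j$. On this span $p(E')$ is invertible for $p(T)=\prod_{0\le i<j}(T-i)$, by a geometric series. So any $m$ with $m\mu=jm$ can be written as $[P'p(E^*)]$.

Now $\alpha(\partial_t^b\,p(E))=0$ if $w\cdot b<j$. By pointwise adjunction and \eqref{gauss}, the form $\kappa\alpha(P'p(E^*))$ thus pairs negligibly with every moderate form
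\begin{equation}\label{normal}
\sum_{w\cdot b<j}g_b(y)\,\alpha(\partial_t^b).
\end{equation}
By Stokes' theorem it also pairs negligibly with differentials of moderate forms. For the last claim it remains to reduce a moderate closed $d$-form of depth $<j$ to the shape \eqref{normal} modulo such differentials.

For $i\le k$ consider the depth $i$ part of the Higgs complex $(\Omega_{Y_s}^\bullet\otimes\mathrm{gr}\,\bS_k,\theta)$ near $y_0$. Filter it by the number of factors other than $e$, minus the form degree. Up to nonzero integer factors, the graded differential is that of the Koszul complex of the independent vectors $\partial_{y_1}e,\dots,\partial_{y_d}e$. Hence:
\begin{equation}\label{koszul}
\begin{gathered}
\text{this complex is exact in degrees $<d$, and its cohomology}\\
\text{in degree $d$ is free on the $\alpha(\partial_t^b)$ with $w\cdot b=i$.}
\end{gathered}
\end{equation}
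For fixed $i$ it has moderate holomorphic splittings.

The part of greatest depth $i$ of a closed form is killed by $\bar\partial+\theta$. Subtracting a differential, we put its $(d,0)$-component in the span of the basis in \eqref{koszul}. That component is then holomorphic, since its $\bar\partial$ lies in the image of $\theta$. By exactness we can remove the components of type $(d-1,1),(d-2,2),\dots$ in turn. Descending induction on $i$ gives \eqref{normal}.

Harmonic forms of norm one are moderate on the fiber by elliptic regularity, as the coefficients of the Laplacian grow polynomially in $k$. So $\iota(m)$ lies in $F_j\bH_k$ and is orthogonal to $F_{j-1}\bH_k$, up to errors smaller than any power of $k$. Thus $(\mu_k-j)\iota(m)$ is smaller than any power of $k$. It is moderate by lemma~\ref{schwarz}, hence negligible by interpolation.
\end{proof}

In particular the eigenspaces of $\mu$ in $\cM$ are mutually orthogonal and nondegenerate. So taking adjoints reverses the weights of $\ad\mu$.

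We also need to compare $k$ with $k+1$. Let $X\mapsto X^+$ be the automorphism that fixes $x,\partial_x,s,\bar s$ and sends $\hbar$ to $\hbar/(1+\hbar)$. For $X\in\hbar^{-1}\cW$, the difference $X^+-X$ lies in $\cW$ and has degree $\ge\deg X+2$. The formula
\[\delta_X(f)=X^+f-fX\]
defines a representation of the Lie algebra $\hbar^{-1}\cW$ on $\cW$ and on $\cW/\hbar\cW$.

\begin{corollary}\label{band}
Each of $x_0:=1,x_1,\dots,x_N$ is killed by $\prod_{a=0}^r(\delta_\mu-a)$.
\end{corollary}

\begin{proof}
Let $m\mu^+=jm$. Then $mx_i\in F_j\cM$. Moreover
\[h(Px_ie^k,Qe^k)=\epsilon_i\,h(Pe^{k+1},e_i\cdot Qe^k),\]
and multiplication by $e_i$ raises the depth by at most $r$. By proposition~\ref{grading} for $k+1$, the element $mx_i$ is orthogonal to $F_{j-r-1}\cM$. So its components for $\mu$ have eigenvalues in $[j-r,j]$. The claim follows since $\cM$ is faithful.
\end{proof}

\section{The period image does not move}\label{image}

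\subsection{Main result}
\begin{proposition}\label{rank}
If \eqref{small} holds, then the period map of $\cY$ has generic rank $d$.
\end{proposition}

We keep the notation of section~\ref{local}. Where the period map is an immersion on the fiber, let $c$ be the squared length, for the curvature form of $L$, of the lift of $\partial_s$ orthogonal to the fiber. We have to show $c(y_0)=0$. We first prove that $c$ is constant on $Y_0$.

\subsection{Algebraic arcs}
Let $\cR=\C[[x,\xi]]$, with its Poisson bracket and the evaluation $\ev$ at the origin. Let $u\in\cR[[s,\bar s]]$ be the class of $\hbar\mu$ modulo $\hbar$. Put $D=\{u,\cdot\}$ and $\delta=\delta_\mu$. A subscript $0$ on $\mu$, $D$ or $\delta$ denotes the value at $s=0$. We have
\begin{equation}\label{leibniz}
\delta(fg)=D(f)g+f\delta(g).
\end{equation}

Functions of $x$ have only weights $\ge0$ for $D_0$, and the $t_j|_{s=0}$ have only positive weights. Taking weight zero components is thus a ring homomorphism $f\mapsto f^0$ on $\C[[x]]$ that kills the equations of $Y_0$. Hence
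\[\gamma(\tau)=\ev(e^{\tau D}x^0)\in\C[[\tau,s,\bar s]]^N\]
is a formal family of arcs in $Y_0$, parametrized by $(s,\bar s)$.

\begin{lemma}\label{laurent}
There are homogeneous coordinates for $\gamma$ that are Laurent polynomials in $z=e^\tau$ over $\C[[s,\bar s]]$ and reduce to $(1,0,\dots,0)$ at $s=0$.
\end{lemma}

\begin{proof}
Let $\mathfrak A$ be the Lie algebra generated by the Taylor coefficients of $\mu$ in $s,\bar s$. Let $\cJ\subset\mathfrak A$ be the ideal generated by those of $q(\ad\mu)\mu_0$, where $q(T)=\prod_{|a|\le\ell}(T-a)$.

By lemma~\ref{peak}(2) and proposition~\ref{grading}, the map $\iota$ intertwines each $X\in\cJ$ with an operator $X_k$ given by the same Lie polynomial in the derivatives of $\mu_k$, with brackets reversed. As $q$ is odd and kills the weights of all small factors, $X_k$ lies in the sum of the large factors. Lemma~\ref{schwarz} for the monodromy algebra, together with \eqref{small}, bounds $\|\ad X_k\|$ by a power of $\log k$. So $\|X_k\|=O(k^{1/4})$ by lemma~\ref{large}.

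A term of negative degree in $X$ would give $\|X_k\|\gg k^{1/2}$ by lemma~\ref{peak}(3). Thus $X$ has degree $\ge0$, which implies $\ev\circ\,\delta_X=0$. So $\ev$ factors through the $\mathfrak A/\cJ$-module $\cR/\cJ\cR$.

By corollary~\ref{band}, the weight zero component of $x_i$ for $\delta_0$ is
\[\hat x_i=\prod_{a=1}^r(1-\delta_0/a)\,x_i.\]
By \eqref{leibniz} we have $\hat x_i=x_i^0\hat x_0$, and $\ev\hat x_0=1$ since $\mu_0$ has degree $\ge0$. So the series $\ev(e^{\tau\delta}\hat x_i)$ are homogeneous coordinates for $\gamma$.

In $(\mathfrak A/\cJ)[[s,\bar s]]$, the element $\mu_0$ is a sum of eigenvectors of $\ad\mu$ with integer eigenvalues in $[-\ell,\ell]$. By corollary~\ref{band} again, $\hat x_i$ is therefore a finite sum of eigenvectors of $\delta$ with integer eigenvalues in $(\cR/\cJ\cR)[[s,\bar s]]$. This proves the lemma.
\end{proof}

Write $\check D=\check D'\times\check D''$, where $\check D'$ is the product of the simple factors whose tangent space is contained in $T_{y_0}Y_0$. As $y_0$ is very general, the same factors have this property at all nearby points of $\cY$. So locally each $Y_s$ is the product of an open subset of $\check D'$ and a submanifold of $\check D''$.

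\begin{lemma}\label{constant}
If $f$ is a local holomorphic function on $Y_0$ pulled back from $\check D''$, then $\ev\{u,f^0\}=0$.
\end{lemma}

\begin{proof}
Consider an algebraic curve in $\check D$ with an arc contained in $Y_0$ and passing through a Hodge generic point near $y_0$. Let $Y'\subset Y_0$ be the Zariski closure of the arc. By \cite{An92} its connected monodromy group $G'$ is normal in $G$. By (H2) on a resolution of $Y'$, the dimension of $Y'$ is at least that of the flag variety of $G'$. So $Y_0$ contains an open subset of a $G'$-orbit through the arc. This orbit is tangent to $\check D'$ by definition, and the arc has constant projection to $\check D''$.

The vectors of Laurent polynomials of bounded degree that are close to $(1,0,\dots,0)$ and map a neighborhood of $z=1$ into $Y_0$ form an analytic germ. Each of its components contains the constant arc at the Hodge generic point $y_0$. So its very general member passes through a Hodge generic point. The derivative of $f$ along the arc at $z=1$ thus vanishes on the reduced germ.

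By lemma~\ref{laurent}, $\gamma$ is a point of this germ with values in the reduced ring $\C[[s,\bar s]]$. Hence $\ev Df^0=\partial_\tau f(\gamma)|_{\tau=0}=0$.
\end{proof}

\begin{lemma}\label{critical}
The point $y_0$ is a critical point of $c|_{Y_0}$.
\end{lemma}

\begin{proof}
By \eqref{adjoint}, the functions $x_i$ and $x_i^*=\epsilon_i\xi_i/(1-x\cdot\xi)$ are coordinates on $\cR$, and
\[\xi_i=\partial_{x_i}\log\Bigl(1+\sum\epsilon_jx_jx_j^*\Bigr).\]
So the symplectic form $\Omega$ is, up to sign, the complexified curvature form of $L$, with $x^*$ in the role of $\bar x$.

For $D$, the function $t_j$ has weights $\ge w_j$ and $t_j^*$ has weights $\le-w_j$. Their differentials are independent, and there are as many of them as nonzero weights on the cotangent space. So they cut out the critical locus of $u$, which is the symplectic submanifold $C_s=Y_s\times\bar Y_s$. Up to a function of $s,\bar s$ alone, $u$ vanishes to second order along $C_s$.

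The coefficient of $s\bar s$ in $u|_{C_0}$ is therefore, up to an additive constant and a sign, $\Omega(A\nu,\bar\nu)$. Here $\nu=\partial_sx(y,0)$ and $A$ is the linearization of $D_0$ along $C_0$. The kernel of $A$ is $TC_0$, and its image is the symplectic orthogonal of $TC_0$. By Griffiths transversality $dt_j(\nu)=0$ for $w_j\ge2$. So the normal component of $\nu$ has weight one and equals $A\nu$. Hence $\Omega(A\nu,\bar\nu)=\pm c$.

The Hamiltonian field of $f^0$ has weight zero. So it is tangent to $C_0$, where it is the Hamiltonian field of $f$. By lemma~\ref{constant}, $\bar\partial c$ vanishes at $y_0$ in all directions orthogonal to $\check D'$. Along $\check D'$ the real function $c$ is constant, because the curvature form is a sum of pull-backs from the two factors.
\end{proof}

\subsection{Conclusion of the proof of proposition \ref{rank}}
Lemma~\ref{critical} applies to all very general points of $Y_0$, so $c$ is a constant $c_0$ on $Y_0$. For $g\in G(\C)$ and points $y,y'$ of the universal cover of $Y_0$, consider the matrix of mixed derivatives
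\[-\partial\bar\partial'\log h(g\,e(y,s),e(y',s'))\qquad\text{at }s=s'=0.\]
Let $c(g,y,y')$ be its determinant divided by that of its fiber block. This function is rational in $g$ and meromorphic in $(y,\bar y')$.

Since $c(1,y,y)=c_0$, we have $c(1,y,y')=c_0$ identically. Moving $y$ by deck transformations shows $c(g,y_0,y_0)=c_0$ for $g$ in the monodromy group of the fiber, wherever it is defined. By Zariski density this holds on all of $G(\C)$.

Now take for $g$ the value at $z$ of the Hodge cocharacter at $y_0$. Up to a scalar it acts by $z^j$ in depth $j$. The first derivatives of $e$ have depth one, so the matrix gets multiplied by $z$. Thus $zc_0=c_0$ for all $z$, and $c_0=0$.\qed

\section{The branch locus does not move}\label{branch}

We now finish the proof of theorem~\ref{D}. Assume \eqref{small} and suppose that $\pi$ is not isotrivial. Restrict to a small very general disk $\Delta\subset S$. We will give incompatible bounds for the rank of the Higgs field on $F_0\bH_k=H^0(Y_s,\omega\otimes L^k)$ at a suitable very general $s\in\Delta$.

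\subsection{An upper bound}
By proposition~\ref{rank}, $\partial_s$ has a unique meromorphic lift $v$ tangent to the fibers of the period map. Let $\sigma$ be a section of $\omega_{\cY/\Delta}\otimes L^k$ that vanishes on the polar divisor of $v$, counted with multiplicities.

Contracting $ds\wedge\sigma$ with $v$ lifts $\sigma$ to a holomorphic $d$-form on the total space. As $\theta(v)=0$, the differential of this form has values in $L^k$. So $\nabla[\sigma]\in F_0\bH_k$. Vanishing on a fixed divisor imposes $O(k^{d-1})$ conditions, hence
\begin{equation}\label{upper}
\rk(\theta|F_0\bH_k)=O(k^{d-1}).
\end{equation}

\subsection{Short constituents}
All fibers $Y_s$ have the same period image $W$, a compact analytic space. Consider the branch divisor of the Stein factorization of $\cY\to W\times\Delta$ over $W^{\mathrm{reg}}\times\Delta$. If it were pulled back from $W$, the $Y_s$ would induce isomorphic covers of a Zariski open subset of $W$. They would then be birational, hence isomorphic since they are canonically polarized.

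So some component of the branch divisor moves. Near a general point of a ramification divisor above it, the map $\cY\to W\times\Delta$ has the form
\[(w,\zeta)\longmapsto(w,\,b(w)+\zeta^n),\qquad n\ge2.\]
We can choose a generator $e$ of $L$ there that depends only on $w$.

Decompose $\bH_k$ over $\Delta$ into subvariations that are irreducible under the monodromy algebra. Call such a constituent \emph{short} if it is contained in $F_{k-1}\bH_k$.

\begin{lemma}\label{short}
For $s$ in a nonempty open subset of $\Delta$, the part of $F_0\bH_k$ lying in short constituents has codimension $\gg k^d$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a nonzero holomorphic section of that part. Let $Q(\partial_s)$ be the differential operator of least order that kills it. The solutions of $Q$ are the coordinates of $\sigma$ in flat frames, so they are single-valued on $\Delta$. All derivatives of $\sigma$ lie in $F_{k-1}\bH_k$.

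Restrict classes to the top cohomology sheaves of the complexes $F_j(\Omega^\bullet_{\cY/\Delta}\otimes\bS_k)$, on the locus where the period map is an immersion on the fibers. By \eqref{koszul} these sheaves inject into one another for $j\le k$. On the sheaf for $j=0$, the connection is the Lie derivative along $v$.

So the function $\sigma/(e^kdw)$ is killed by $Q$ along each punctured disk $w=\mathrm{const}$, $\zeta\ne0$. On such a disk it is thus a function of $s$ alone. In other words, it is invariant under $\zeta\mapsto e^{2\pi i/n}\zeta$.

This identifies the jets of $\sigma$ at two distinct general points of $Y_s$. As $L$ is big, the sections of $\omega\otimes L^k$ separate jets of order $\epsilon k$ at these two points, for some $\epsilon>0$ and all large $k$.
\end{proof}

\subsection{Conclusion of the proof of theorem \ref{D}}
Consider a constituent that meets $F_0\bH_k$ and is not short. By \eqref{small} and lemma~\ref{large}, the large factors contribute only $O(k^{1/4})$ to the range of its depths. So for large $k$ it is a tensor product $A\otimes B$, where $A$ is a nontrivial irreducible representation of a small factor $\fm_i$ of positive level.

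Let $A_0$ and $B_0$ be the parts of least depth. No nonzero vector of $A_0$ is killed by the whole depth one part of $\fm_i$, since the parts of depth $\pm1$ generate $\fm_i$. By (H1), this part is spanned by at most $\dim\fm_i$ Levi conjugates of the component $\theta_i$ of the Higgs field. Hence
\[\rk(\theta_i|A_0)\ge\dim A_0/\dim\fm_i.\]
The kernel of $\theta$ on $A_0\otimes B_0$ is contained in $\ker\theta_i\otimes B_0$, and $\dim\fm_i$ is bounded independently of $k$. Summing over the constituents and using lemma~\ref{short}, we get $\rk(\theta|F_0\bH_k)\gg k^d$. This contradicts \eqref{upper}.\qed

\end{document}
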